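\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainlemma}[thm]{Main Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Periodic subgroups of division rings of positive characteristic}
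\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every positive characteristic there is a division ring
whose multiplicative group contains an infinite periodic group on two
generators, so the Burnside problem for division rings has a negative answer
there. We also determine the primes $p$ for which this group can be a
$p$-group: all except $2$ and the characteristic.
\end{abstract}

\maketitle

\section{Introduction}

For any class of groups one can ask the question of Burnside: must a finitely
generated periodic group in the class be finite? The answer is no for groups
in general \cite{Golod}, and yes for groups of matrices over a field, by a
classical theorem of Schur. The class studied here consists of the subgroups
of $D^\times$, where $D$ is a division ring. For these the question is known
as the \emph{general Burnside problem for division rings}; see \cite{SW,HMM}
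for background. Recall that a group is \emph{periodic} if all its elements
have finite order, and a \emph{$p$-group} if these orders are powers of the
prime $p$.

In positive characteristic the problem takes a sharp form. Herstein
\cite{Her53} showed that the finite subgroups of $D^\times$ are then cyclic.
A periodic subgroup is therefore locally finite if and only if it is abelian.
So the problem asks whether two roots of unity which do not commute can
generate a periodic group. We show that they can.

\begin{thm}\label{thm:intro}
Let $\ell$ be a prime and let $p\neq\ell$ be an odd prime. There is a
division ring $D$ of characteristic $\ell$ such that $D^\times$ contains an
infinite $p$-group generated by two elements.
\end{thm}

Both restrictions on $p$ are necessary (Corollary \ref{cor:primes}).

The idea is to list the elements of a free group and make them periodic one at
a time, by relations of the form $w^{q}=\zeta$. Here $q$ is a power of $p$,
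and $\zeta$ is a central root of unity with no $p$-th root in the ground
field, so that each such $w$ generates a field. If after finitely many steps
we can find a virtually abelian quotient with no torsion except of this kind,
then a theorem of Moody produces a division ring. An ultraproduct of these
division rings finishes the job. Most of the work goes into controlling the
torsion.

Section \ref{sec:fill} does this for quotients of free pro-$p$ groups by power
relations. In Section \ref{sec:div} we construct the division rings. Notation
is introduced where it is first needed.

\section{Power relations in free pro-$p$ groups}\label{sec:fill}

\subsection{Introduction}

Osin \cite{Osin} and Schlage-Puchta \cite{SP} obtained infinite periodic
groups by imposing relations $w^q=1$ with rapidly growing exponents, and
estimating the mod $p$ homology of subgroups of finite index. Such estimates
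do not describe the finite subgroups. For abstract groups, small cancellation
theory does describe them, and Wise's malnormal special quotient theorem
\cite{Wise} supplies many finite quotients. But that theorem applies to the
multiples of an exponent whose prime divisors cannot be prescribed. A division
ring of characteristic $\ell$ has no element of order $\ell$, so we need to
prescribe them.

For this reason we work with pro-$p$ groups. In place of small cancellation we
use an inequality between the rank of a cup product and a second Betti number.
It can be checked in a single open subgroup, and so it survives the addition
of high powers. The use of cup products to bound cohomological dimension goes
back to Serre and Labute; see \cite{Labute}.

Throughout this section $p$ is odd and $F$ is a free pro-$p$ group of finite
rank $d$. Subgroups are closed, homomorphisms are continuous, and $\gen{g}$ is
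the closed subgroup generated by $g$. An open subgroup $U\le F$ is again free
of finite rank, so $U^{\ab}$ is a free $\Zp$-module. We write $\Phi(U)$ for
its Frattini subgroup and $H_1(U)=U/\Phi(U)$.

\subsection{Elevations and their relations}

A \emph{family} is a finite tuple $\w=(w_i)_{i\in I}$ of elements of $F$. Fix
a family, and let $U\le F$ be open.

\begin{defn}
For each $i\in I$ and each orbit of $\gen{w_i}$ on $U\backslash F$, pick a
coset $Ug$ in the orbit and let $m$ be the size of the orbit. The element
$gw_i^mg^{-1}\in U$ is an \emph{elevation} of $w_i$. It is well defined up to
conjugacy in $U$. Let $E(U)$ be the family of all elevations, one for each
$i$ and each orbit, and put
\begin{align*}
K(U)&=\Bigl\{\xi\in\Fp^{E(U)} \Bigm| \sum_z\xi_z[z]=0\text{ in }H_1(U)\Bigr\},
\qquad h(U)=\dim K(U),\\
Z(U)&=\{\chi\in\Hom(U,\Fp)\mid\chi(z)=0\text{ for all }z\in E(U)\}.
\end{align*}
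\end{defn}

If $V\le U$ is open, then $E(V)$ is also the family of elevations to $V$ of
the family $E(U)$. So each member of $E(V)$ lies over a member of $E(U)$, and a
vector $\xi\in\Fp^{E(U)}$ pulls back to a vector $\xi_V\in\Fp^{E(V)}$.

Let $\chi,\chi'\in\Hom(U,\Fp)$. Since $U$ is free, the pair $(\chi,\chi')$
lifts to a homomorphism into the Heisenberg group of order $p^3$. That is,
there is a continuous function $f\colon U\to\Fp$ with
\begin{equation}\label{eq:heis}
f(gg')=f(g)+f(g')+\chi(g)\chi'(g').
\end{equation}
It is unique up to adding a character, and it satisfies
\begin{equation}\label{eq:conj}
f(gzg^{-1})=f(z)+\chi(g)\chi'(z)-\chi(z)\chi'(g).
\end{equation}
Hence for $\xi\in K(U)$ the formula
\[
\omega_\xi(\chi,\chi')=\sum_{z\in E(U)}\xi_zf(z)
\]
defines a bilinear form on $Z(U)$. It depends linearly on $\xi$, and depends
neither on $f$ nor on the choice of the elevations.

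\begin{rem}\label{rem:graph}
Fix a basis of $F$. Let $X$ be the rose with $d$ petals and $X_U$ its cover
corresponding to $U$. Then $H_1(U)=H_1(X_U;\Fp)$ and
$\Hom(U,\Fp)=H^1(X_U;\Fp)$.

The objects just defined depend on the elevations only modulo
$\Phi(\Phi(U))$. So in a statement about finitely many open subgroups we may
replace each $w_i$ by a sufficiently close non-empty word in the basis. These
words define a disjoint union of circles $S$, with a map $S\to X$ taking edges
to edges. Its pull-back $S_U\to X_U$ has one circle for each elevation.

A vector $\xi$ lies in $K(U)$ exactly when the corresponding $1$-chain of
$X_U$ is zero. The chain of $\xi_V$ is the pull-back of the chain of $\xi$, so
\begin{equation}\label{eq:transfer}
\xi\in K(U)\iff\xi_V\in K(V).
\end{equation}
\end{rem}

For $\xi\in K(F)$, let $s(\xi,U)$ be the rank of $\omega_{\xi_U}$ on $Z(U)$.

We also need a version relative to a subfamily $\w'\subseteq\w$. Primes will
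mark the objects attached to $\w'$. Let $t(\xi,U)$ be the rank of the pairing
\begin{equation}\label{eq:pairing}
\bigl(Z(U)\oplus\Fp^{E(U)}\bigr)\times Z'(U)\to\Fp,\qquad
\bigl((\chi,\nu),\chi'\bigr)\mapsto
\sum_{z\in E(U)}(\xi_U)_z\bigl(f(z)+\nu_z\chi'(z)\bigr).
\end{equation}
By \eqref{eq:conj}, a different choice of elevations changes $\nu$ by a linear
function of $\chi$, and does not change the rank. Put
$n=|E(U)\setminus E'(U)|$. As $Z(U)$ has codimension at most $n$ in $Z'(U)$,
we have, at the subgroup $U$,
\begin{equation}\label{eq:compare}
h'\le h\le h'+n,\qquad s\le t\le s+n,\qquad s'-2n\le s\le s',
\end{equation}
the last provided that $\xi$ is supported on $\w'$. In particular $t=s$ if
$\w'=\w$. Taking $\chi=0$ in \eqref{eq:pairing} gives
\begin{equation}\label{eq:lower}
t(\xi,U)\ \ge\ \dim\operatorname{span}\{[z]\mid(\xi_U)_z\ne0\}
\quad\text{in }H_1(U)/\operatorname{span}E'(U).
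\end{equation}

\subsection{What we get from covers of degree $p$}

The first inequality below is the familiar monotonicity of mod $p$ Betti
numbers in $p$-towers \cite{Farber,BLLS}. The second is proved by the same
method.

\begin{lem}\label{lem:mono}
Let $V\le U$ be open subgroups of $F$ and $\xi\in K(F)$. Then
$h(V)\le[U:V]\,h(U)$ and
\[
t(\xi,V)-h(V)-h'(V)\ \ge\ [U:V]\bigl(t(\xi,U)-h(U)-h'(U)\bigr).
\]
In particular $s(\xi,V)-2h(V)\ge[U:V]\bigl(s(\xi,U)-2h(U)\bigr)$.
\end{lem}

\begin{proof}
We may assume that $[U:V]=p$ and, by Remark \ref{rem:graph}, that the $w_i$
are words. Orient the edges of $S_U$ along the circles. With coefficients in
$\Fp$, define
\[
\delta\colon C^1(X_U)\oplus C^0(S_U)\to C^1(S_U),\qquad
\delta(a,u)=du-a|_{S_U}.
\]
Its cokernel is the dual of $K(U)$. Define $\delta'$ in the same way from
$S'_U$. On the product of the domains of $\delta$ and $\delta'$ consider the
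bilinear form
\[
B\bigl((a,u),(b,u')\bigr)=\sum_e\xi(e)\,\frac{u(e^-)+u(e^+)}{2}\,b(e).
\]
Here $e$ runs over the edges of $S_U$, with end points $e^\pm$, and $\xi(e)$ is
the coefficient in $\xi_U$ of the circle containing $e$.

We check that $B$ has rank $t(\xi,U)$ on $\ker\delta\times\ker\delta'$. On this
space $a$ and $b$ represent characters $\chi\in Z(U)$ and $\chi'\in Z'(U)$. For
a path $\alpha=e_1\cdots e_r$ in $X_U$ let
\[
J(\alpha)=\sum_{i<j}a(e_i)b(e_j)+\frac12\sum_ja(e_j)b(e_j).
\]
Then $J(\alpha\beta)=J(\alpha)+J(\beta)+a(\alpha)b(\beta)$, and $J$ vanishes on
an edge followed by its inverse. So on based loops $J$ is a function $f$ as in
\eqref{eq:heis}. Let $c$ be a circle of $S_U$, read from a vertex where $u$ has
the value $u_0$, and let $z=\alpha c\alpha^{-1}$ be the corresponding
elevation. Since $a(c)=0$ we have $f(z)=J(c)+a(\alpha)\chi'(z)$. Since $du=a$
on $c$, this circle contributes $(\xi_U)_z\bigl(J(c)+u_0\chi'(z)\bigr)$ to $B$.
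Thus $B$ is the pairing \eqref{eq:pairing} with $\nu_z=u_0-a(\alpha)$. Every
triple $\chi,\nu,\chi'$ arises in this way, so the ranks agree.

Consequently the block matrix
\[
\mathcal M_U=\begin{pmatrix}B&\delta^{T}\\ \delta'&0\end{pmatrix}
\]
has rank
$\rk\delta+\rk\delta'+t(\xi,U)=\epsilon(U)+t(\xi,U)-h(U)-h'(U)$, where
$\epsilon(U)$ is the number of edges of $S_U$ plus the number of edges of
$S'_U$. Note that $\epsilon(V)=p\,\epsilon(U)$.

The group $U/V$ permutes the cells of $X_V$ and $S_V$ freely and preserves
$\mathcal M_V$. So $\mathcal M_V$ is a matrix over the local ring $\Fp[U/V]$,
and its image under the augmentation is $\mathcal M_U$. A non-zero minor of
$\mathcal M_U$ lifts to a unit, whence
$\rk_{\Fp}\mathcal M_V\ge p\rk\mathcal M_U$. This is the second inequality.
The same argument applied to $\delta$ gives the first.
\end{proof}

Let $L$ be a normal subgroup of $F$, and let $U$ decrease to $L$ through open
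normal subgroups. By Lemma \ref{lem:mono} the ratios of $h(U)$, $s(\xi,U)$ and
$t(\xi,U)$ to $[F:U]$ converge. Call the limits $\bar h(L)$, $\bar s(\xi,L)$
and $\bar t(\xi,L)$.

\begin{rem}\label{rem:infinite}
Suppose that the members of $\w$ outside $\w'$ have infinite order modulo $L$.
Then $|E(U)\setminus E'(U)|=o([F:U])$. By \eqref{eq:compare}, at $L$ we get
$\bar h=\bar h'$ and $\bar t=\bar s$, and also $\bar s=\bar s'$ if $\xi$ is
supported on $\w'$.
\end{rem}

For $\chi\in Z(U)$ let $A_\chi\colon K(U)\to Z(U)^*$ be the map
$\xi\mapsto\omega_\xi(\chi,\cdot)$.

\begin{lem}\label{lem:step}
Let $0\ne\chi\in Z(U)$ and $V=\ker\chi$. Let $\pi\colon K(V)\to K(U)$ be
summation over the fibres of $E(V)\to E(U)$. Then $A_\chi\pi=0$, and
$h(V)\le p\,h(U)-\rk A_\chi$.
\end{lem}

\begin{proof}
Each $z\in E(U)$ has $p$ elevations to $V$. They are conjugates of $z$ in $U$,
so $\pi$ does map $K(V)$ to $K(U)$. Let $\chi'\in Z(U)$ and let $f$ be as in
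\eqref{eq:heis}. Then $f|_V$ is a character, and by \eqref{eq:conj} it takes
the value $f(z)$ on each elevation of $z$. So for $\eta\in K(V)$ we get
$\omega_{\pi\eta}(\chi,\chi')=\sum_{y\in E(V)}\eta_yf(y)=0$.

A generator $\tau$ of $U/V$ acts on $K(V)$, permuting each fibre cyclically.
By \eqref{eq:transfer} the kernel of $\tau-1$ has dimension $h(U)$, so that of
$(\tau-1)^{p-1}$ has dimension at most $(p-1)h(U)$. Also
$(\tau-1)^{p-1}\eta=(\pi\eta)_V$, so the image of $(\tau-1)^{p-1}$ has
dimension at most $\dim\ker A_\chi=h(U)-\rk A_\chi$. Add the two bounds.
\end{proof}

\subsection{What we get from symmetry}

If $U$ is normal in $F$, then $F/U$ acts by conjugation on $E(U)$, $K(U)$ and
$Z(U)$, compatibly with $\omega$. It is transitive on the elevations of each
$w_i$. So by \eqref{eq:transfer} the fixed vectors of $K(U)$ are the $\xi_U$
with $\xi\in K(F)$. A finite $p$-group acting on a non-zero $\Fp$-space fixes a
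non-zero vector, which gives the following.

\begin{lem}\label{lem:socle}
If $U$ is open and normal in $F$, then every non-zero $F$-invariant subspace of
$K(U)$ contains $\xi_U$ for some $0\ne\xi\in K(F)$.
\end{lem}

The next lemma is a variant of an observation of Flanders \cite{Flanders} that
holds over small fields. For a space $\A$ of linear maps and a subspace $K'$
of their domain, $\A K'$ denotes the sum of the images of $K'$.

\begin{lem}\label{lem:flanders}
Let $\A$ be a vector space of linear maps between two finite-dimensional
spaces, all of rank at most $\rho$. Then the domain has a subspace $K_0$ of
codimension at most $2\rho$ with $\dim\A K_0\le2\rho$.
\end{lem}

\begin{proof}
We may assume that $\rho>0$ is the rank of some $A\in\A$, and we use induction
on $\rho$. Choose bases in which
$A=\left(\begin{smallmatrix}I_\rho&0\\0&0\end{smallmatrix}\right)$. Let
$B\in\A$ induce a map $\ker A\to\coker A$ of rank $r$, and choose an invertible
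$r\times r$ submatrix of the lower right block of $B$. Adjoining the first
$\rho$ rows and columns gives a submatrix of $B-aA$ of rank
$r+\rk(Q-aI_\rho)$, where the Schur complement $Q$ does not depend on the
scalar $a$. One of $Q$ and $Q-I_\rho$ has rank at least $\rho/2$, so
$r\le\rho/2$.

By induction, $\ker A$ has a subspace $K_0$ of codimension at most $\rho$ such
that the image of $\A K_0$ in $\coker A$ has dimension at most $\rho$. This
$K_0$ is as required.
\end{proof}

\begin{prop}\label{prop:vanish}
Let $U_1\ge U_2\ge\cdots$ be open normal subgroups of $F$ with intersection
$L$. Let $Y_j\subseteq Z(U_j)$ be $F$-invariant subspaces consisting of
characters that vanish on $L$. Suppose there is $c>0$ such that, for all $j$
and all $0\ne\xi\in K(F)$, the form $\omega_{\xi_{U_j}}$ has rank at least
$c[F:U_j]$ on $Y_j$. Then $\bar h(L)=0$.
\end{prop}

\begin{proof}
Suppose that $\kappa=\bar h(L)>0$, and let $\varepsilon>0$. Choose $U=U_j$, of
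index $n$, with $h(U)\le(\kappa+\varepsilon)n$, and put $Y=Y_j$. If
$0\ne\chi\in Y$, then $\ker\chi$ contains $L$ and hence some $U_{j'}$. So
$h(\ker\chi)\ge\kappa pn$ by Lemma \ref{lem:mono}, and
$\rk A_\chi\le p\varepsilon n$ by Lemma \ref{lem:step}.

Let $\A$ be the space of maps $K(U)\to Y^*$ induced by the $A_\chi$ with
$\chi\in Y$. Lemma \ref{lem:flanders} gives $K_0\subseteq K(U)$ with
$\dim K_0\ge(\kappa-2p\varepsilon)n$ and $\dim\A K_0\le2p\varepsilon n$. For
subspaces $K'\subseteq K(U)$ define
\[
\varphi(K')=\dim\A K'-\frac{c}{|I|}\dim K'.
\]
If $\varepsilon$ was chosen small enough, then $\varphi(K_0)<0$.

The function $\varphi$ is $F$-invariant and satisfies
$\varphi(K'+K'')+\varphi(K'\cap K'')\le\varphi(K')+\varphi(K'')$. So the sum
$K_1$ of all the subspaces at which $\varphi$ is minimal is again such a
subspace, and it is $F$-invariant. From $\varphi(K_1)<0$ and
$\dim K_1\le|I|n$ we get $K_1\ne0$ and $\dim\A K_1<cn$. But by Lemma
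\ref{lem:socle}, $K_1$ contains some $\xi_U\ne0$, and $\dim\A\xi_U$ is the rank
of $\omega_{\xi_U}$ on $Y$. This is at least $cn$, a contradiction.
\end{proof}

\subsection{Good pairs}

\begin{defn}
An open normal subgroup $U$ of $F$ \emph{certifies} $\w$ if $s(\xi,U)>2h(U)$
for every $0\ne\xi\in K(F)$. A pair $(\w,R)$, with $R$ normal in $F$, is
\emph{good} if the following hold.
\begin{enumerate}
\item Each $w_i$ has finite order $q_i$ modulo $R$, and $R$ is the normal
closure of the $w_i^{q_i}$.
\item $R$ is contained in a subgroup that certifies $\w$.
\end{enumerate}
\end{defn}

We allow $q_i=1$. The empty family, together with $R=1$, is a good pair.

Fix a good pair $(\w,R)$. Let $G=F/R$ and let $C_i\le G$ be the image of
$\gen{w_i}$. Call an open normal subgroup $U$ of $F$ \emph{deep} if it contains
$R$, certifies $\w$, and each $w_i$ has order $q_i$ modulo $U$. By Lemma
\ref{lem:mono}, all sufficiently small open normal subgroups containing $R$ are
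deep.

If $U$ is deep, its elevations are conjugates of the $w_i^{q_i}$, and they
generate $R$ as a normal subgroup of $U$. Hence $Z(U)=\Hom(U/R,\Fp)$. Put
\[
U^+=\Phi(U)R=\bigcap_{\chi\in Z(U)}\ker\chi.
\]
This is again deep, and the subgroups obtained by iterating $U\mapsto U^+$ have
intersection $R$.

\begin{lem}\label{lem:good}
Let $N$ be deep.
\begin{enumerate}
\item $\bar h(R)=0$, and $\bar s(\xi,R)>0$ for all $0\ne\xi\in K(F)$.
\item Let $U\le N$ be deep, and let $Y\subseteq Z(U)$ be an $F$-invariant
subspace of codimension at most $h(U)$. Then for every $0\ne\eta\in K(N)$ the
form $\omega_{\eta_U}$ has rank at least $[N:U]/[F:N]$ on $Y$.
\item The summation map $\pi\colon K(N^+)\to K(N)$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:mono}, $s(\xi,U)-2h(U)\ge[N:U]$ for all deep $U\le N$ and all
$0\ne\xi\in K(F)$. Part (1) follows from this and Proposition
\ref{prop:vanish}, with $Y_j=Z(U_j)$.

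For (2), Lemma \ref{lem:socle} shows that some $\xi_N\ne0$ is a linear
combination of the conjugates of $\eta$, of which there are at most $[F:N]$.
The form $\omega_{\xi_U}$ has rank at least $s(\xi,U)-2h(U)\ge[N:U]$ on $Y$.
The forms attached to the conjugates of $\eta_U$ all have the same rank on $Y$,
and rank is subadditive.

For (3), note that $\pi$ factors through $K(\ker\chi)$ for each
$0\ne\chi\in Z(N)$. By Lemma \ref{lem:step}, $\omega_\eta=0$ for every $\eta$
in the image of $\pi$. The image is $F$-invariant and $N$ certifies $\w$, so
the image is zero by Lemma \ref{lem:socle}.
\end{proof}

Part (3) is a form of asphericity. We deduce from it a description of the
torsion, by the argument of Serre and Huebschmann \cite{Hue}.

\begin{prop}\label{prop:torsion}
Every non-trivial element of finite order of $G$ fixes exactly one point of
$\Sigma=\bigsqcup_iG/C_i$. Consequently it is conjugate into some $C_i$ and has
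finite centralizer, and $N/R$ is torsion-free for every deep $N$.
\end{prop}

\begin{proof}
For deep $U$ consider the complex of $F/U$-modules
\[
0\to\Fp\to C^0(X_U)\to C^1(X_U)\to\Fp^{E(U)}\to0,
\]
in which the last map evaluates a cohomology class on the elevations. Its
cohomology is $Z(U)$ at $C^1(X_U)$, is $K(U)^*$ at $\Fp^{E(U)}$, and vanishes
elsewhere. Pulling back to $U^+$ kills $Z(U)$ by the definition of $U^+$, and
kills $K(U)^*$ by Lemma \ref{lem:good}(3). So the direct limit over all deep
$U$ is an exact sequence
\[
0\to\Fp\to\mathcal C(G)\to\mathcal C(G)^d\to\mathcal C(\Sigma)\to0,
\]
where $\mathcal C$ denotes locally constant functions to $\Fp$.

Let $A\le G$ have order $p$. Then $\mathcal C(G)$ is a free $\Fp[A]$-module, so
in Tate cohomology
$\hat H^0(A,\mathcal C(\Sigma))\cong\hat H^2(A,\Fp)\cong\Fp$. On the other
hand, restriction to the fixed set identifies
$\hat H^0(A,\mathcal C(\Sigma))$ with $\mathcal C(\Sigma^A)$. Indeed, an
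invariant function that vanishes on $\Sigma^A$ is supported on a clopen set
where $A$ acts freely, and is therefore a norm. So $\Sigma^A$ is a single
point.

A non-trivial element of finite order has a power of order $p$, and it must fix
the unique fixed point of that power. So must its centralizer. Finally, $N/R$
meets the conjugates of the $C_i$ trivially.
\end{proof}

\begin{prop}\label{prop:psi}
For every $e\ge1$ there are a deep subgroup $N$ and a homomorphism
$\psi\colon N\to\Zz/p^e$, invariant under conjugation by $F$, with
$\psi(w_i^{q_i})=1$ for all $i$.
\end{prop}

\begin{proof}
Let $V_0$ be deep and $V_{j+1}=V_j^+$. For $\eta\in\Zp^{E(V_j)}$ write
$\partial\eta=\sum_z\eta_z[z]\in V_j^{\ab}$. Suppose that $j\ge1$ and $p^j$
divides $\partial\eta$. By Lemma \ref{lem:good}(3), summing $\eta$ over the
fibres gives $p\eta'$ for some $\eta'\in\Zp^{E(V_{j-1})}$. As $V_{j-1}^{\ab}$
is torsion-free, $p^{j-1}$ divides $\partial\eta'$. By induction on $j$, $p^j$
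divides $\sum_z\eta_z$.

So sending every elevation to $1$ defines a homomorphism from a submodule of
$V_e^{\ab}/p^e$ to $\Zz/p^e$. As $\Zz/p^e$ is self-injective, it extends to
$\psi\colon V_e\to\Zz/p^e$. The finitely many conjugates of $\psi$ under $F$
agree on $R$. Let $N$ be the subgroup on which they all agree.
\end{proof}

\subsection{Adding a relation}

\begin{mainlemma}\label{lem:main}
Let $(\w,R)$ be a good pair, $U_0$ an open normal subgroup of $F$ containing
$R$, and $\gamma\in F$. Then there is a good pair $(\w^*,R^*)$ such that
$R\le R^*\le U_0$ and $\gamma$ has finite order modulo $R^*$.
\end{mainlemma}

\begin{proof}
We may assume that $\gamma$ has infinite order in $G$. The plan is to treat
first the easy case of an element that creates no new relation in homology,
and then to reduce to this case inside an open subgroup.

Start with any deep subgroup, and let $z_0$ generate its intersection with
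$\gen\gamma$. Iterating $N\mapsto N^+$, we reach a deep subgroup $N$ with
$z_0\in N\setminus N^+$. For $z\in N\setminus N^+$ and $q$ a power of $p$, let
$R_q$ be the normal closure in $N$ of $R$ and $z^q$. These subgroups decrease
to $R$ as $q$ grows.

\begin{claim}\label{cl:primitive}
Let $z\in N\setminus N^+$, and let $\z$ be the family $E(N)\cup\{z\}$ in the
free pro-$p$ group $N$. For all large $q$, $(\z,R_q)$ is a good pair in $N$.
\end{claim}

\begin{proof}
The class of $z$ is not in the span of $E(N)$ in $H_1(N)$, so adding $z$ does
not change $K(N)$. For the family $E(N)$ in $N$, Lemma \ref{lem:good}(1,2) gives
$\bar h(R)=0$ and $\bar s(\eta,R)>0$ for all $0\ne\eta\in K(N)$. As $N/R$ is
torsion-free, Remark \ref{rem:infinite} gives the same for $\z$. Since $K(N)$
is finite, some open normal subgroup of $N$ containing $R$ certifies $\z$. It
contains $R_q$ for all large $q$.
\end{proof}

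The members of $E(N)$ are trivial in $N/R_q$. So for large $q$, Proposition
\ref{prop:torsion} tells us two things about $N/R_q$. Every element of finite
order is conjugate into the image of $\gen z$. Also, this image is malnormal:
it meets trivially its conjugates by elements outside it. Letting $q$ grow, we
see that the image of $\gen z$ is malnormal in $N/R$.

\begin{claim}\label{cl:root}
Let $P\cong\Zp$ be the image of $\gen{z_0}$ in $G$, and let
$H=\{g\in G\mid gPg^{-1}\cap P\ne1\}$. Then $H\cong\Zp$ and $H\cap(N/R)=P$.
\end{claim}

\begin{proof}
Non-trivial subgroups of $P$ are open in $P$, so $H$ is a group. By
malnormality $H\cap(N/R)=P$. Hence $H$ is closed, and $P$ is normal in $H$ of
finite $p$-power index. Since $p$ is odd, $\Zp$ has no automorphism of order
$p$, so $P$ is central in $H$. Every element of $H$ thus has infinite
centralizer, and $H$ is torsion-free by Proposition \ref{prop:torsion}. By
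Schur's theorem the commutator subgroup of $H$ is finite, so it is trivial. A
torsion-free abelian pro-$p$ group containing $\Zp$ with finite index is
isomorphic to $\Zp$.
\end{proof}

Let $v\in F$ lift a generator of $H$. Then $\gamma\in\gen vR$. Let $\w^*$ be
$\w$ with $v$ added.

\begin{claim}\label{cl:positive}
Let $\xi\in K(F)$ be a relation of the family $\w^*$ in which the coefficient
of $v$ is not zero. Then $\bar s(\xi,R)>0$.
\end{claim}

\begin{proof}
Let $z_1,\dots,z_r$ be the elevations of $v$ to $N$, where $z_1$ generates
$\gen v\cap N$. The image of $z_1$ generates $P$, so $z_1\notin N^+$. We apply
Claim \ref{cl:primitive} and its notation with $z=z_1$.

For $j\ge2$ we have $z_j=gz_1g^{-1}$ with $g\notin N\gen v$. If $z_j$ were
conjugate into $P$ in $N/R$, then some element of $Ng$ would map into $H$,
which is impossible. By compactness, for large $q$ no $z_j$ with $j\ge2$ is
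conjugate into the image of $\gen{z_1}$ in $N/R_q$. Fix such a $q$ for which
$(\z,R_q)$ is good. Then $z_2,\dots,z_r$ have infinite order modulo $R_q$. Let
$q'$ be the order of $z_1$ modulo $R_q$.

Now work in $N$, with the family $E(N)\cup\{z_1,\dots,z_r\}$, the subfamily
$E(N)$ in the role of $\w'$, and the relation $\xi_N$. Here $E(N)$ still
denotes the elevations of $\w$. Write $h_\z$ for the function $h$ of the
intermediate family $\z$. Lemma \ref{lem:good}(1), applied to $(\z,R_q)$, gives
$\bar h_\z(R_q)=0$. Hence $\bar h'(R_q)=0$, and $\bar h(R_q)=0$ by Remark
\ref{rem:infinite}.

Let $U\ge R_q$ be a small open normal subgroup of $N$. Then $z_1$ has
$[N:U]/q'$ elevations to $U$, all with non-zero coefficient in $\xi_U$. Modulo
$E'(U)$ they span a space of dimension at least $[N:U]/q'-h_\z(U)$. By
\eqref{eq:lower}, $\bar t(\xi_N,R_q)\ge1/q'$. So we can choose $U\ge R_q$ with
\[
t(\xi_N,U)-h(U)-h'(U)>0.
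\]
This $U$ contains $R$, so Lemma \ref{lem:mono} gives $\bar t(\xi_N,R)>0$. All
of $z_1,\dots,z_r$ have infinite order modulo $R$, so
$\bar s(\xi_N,R)=\bar t(\xi_N,R)>0$ by Remark \ref{rem:infinite}. Up to the
factor $[F:N]$, this number is $\bar s(\xi,R)$.
\end{proof}

By Lemma \ref{lem:good}(1) and Remark \ref{rem:infinite}, the family $\w^*$ has
$\bar h(R)=0$, and $\bar s(\xi,R)>0$ for its non-zero relations not involving
$v$. With Claim \ref{cl:positive}, it follows that some open normal subgroup
$U\ge R$ certifies $\w^*$. Choose a power $q$ of $p$ with $v^q\in U\cap U_0$,
and let $R^*$ be the normal closure in $F$ of $R$ and $v^q$.
\end{proof}

\subsection{Virtually abelian quotients}

The last result of this section is a pro-$p$ form of Agol's RFRS condition
\cite{Agol}; compare the RFR$p$ groups of Koberda and Suciu \cite{KS}.

\begin{prop}\label{prop:cryst}
Let $(\w,R)$ be a good pair and $N$ a deep subgroup. There are normal subgroups
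$M_j\le N_j\le N$ of $F$, for $j\ge0$, such that the $M_j$ decrease to $R$,
each $N_j$ is open, each $N_j/M_j$ is abelian, and each $N/M_j$ is
torsion-free.
\end{prop}

\begin{proof}
Let $N_0=N$. Given $N_j$, let $M_j$ be the intersection of the kernels of all
homomorphisms $N_j\to\Zp$ that vanish on $R$. Let $Y_j\subseteq Z(N_j)$ consist
of their reductions modulo $p$, and put
$N_{j+1}=\bigcap_{\chi\in Y_j}\ker\chi$. The $N_j$ are deep,
$M_{j+1}\le M_j\le N_{j+1}$, and $N_j/M_j$ is torsion-free abelian. An element
of $N_i\setminus N_{i+1}$ has infinite order modulo $M_i$, so $N/M_j$ is
torsion-free. It remains to show that $L=\bigcap_jN_j$ equals $R$.

We note two facts. First, a homomorphism $N_j/R\to\Zp$ maps $N_{j+k}$ into
$p^k\Zp$, by induction on $k$, so it vanishes on $L$. Second, if $N_j$ has rank
$m$, then $\dim Y_j\ge m-|E(N_j)|$ and $\dim Z(N_j)=m-|E(N_j)|+h(N_j)$. So
$Y_j$ has codimension at most $h(N_j)$ in $Z(N_j)$.

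Suppose that $L\ne R$. A non-zero character $L/R\to\Fp$ extends to some
$N_i/R$, so there is $w\in L\setminus N_i^+$. Consider the family
$\z=E(N_i)\cup\{w\}$ in $N_i$. Adding $w$ does not change $K(N_i)$. For
$j\ge i$, the elevations of $w$ to $N_j$ lie in $L$, so $Y_j$ vanishes on all
the elevations of $\z$. By Lemma \ref{lem:good}(2), Proposition
\ref{prop:vanish} applies to $\z$ and the subgroups $N_j$, $j\ge i$. It gives
$h_\z(N_j)/[N_i:N_j]\to0$.

On the other hand, $w$ has $[N_i:N_j]$ elevations to $N_j$, and they are killed
by every homomorphism $N_j\to\Zp$ that kills $E(N_j)$. So all the elevations of
$\z$ together span a submodule of $N_j^{\ab}$ of rank at most $|E(N_j)|$. Their
span modulo $p$ then has dimension at most $|E(N_j)|$. Hence
$h_\z(N_j)\ge[N_i:N_j]$, a contradiction.
\end{proof}

\section{$p$-subgroups of division rings}\label{sec:div}

\subsection{Introduction}

The finite subgroups of division rings were classified by Herstein
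\cite{Her53} in positive characteristic and by Amitsur \cite{Amitsur} in
characteristic zero. The locally finite ones are treated in \cite{SW}. Periodic
subnormal subgroups of $D^\times$ are central \cite{Her78}. To our knowledge,
no non-abelian periodic subgroup of a division ring of positive characteristic
was known.

Our groups resemble the central extensions of Burnside groups studied by Adian
\cite{Adian}, in that a power of each defining word is identified with a
central element. To put them into division rings we use the method by which
Kropholler, Linnell and Moody \cite{KLM} proved the zero divisor conjecture for
soluble groups. The idea of applying that method to amenable quotients with
controlled torsion comes from work on the Atiyah conjecture, in particular
\cite{LS,Schreve}.

\subsection{What we get from Moody's theorem}

We use two results from the literature. For a Noetherian ring $\Lambda$, let
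$G_0(\Lambda)$ be the Grothendieck group of its finitely generated modules.

\begin{fact}[\cite{Her53}]\label{fact:herstein}
A finite subgroup of the multiplicative group of a division ring of positive
characteristic is cyclic.
\end{fact}

\begin{fact}[\cite{Moody}]\label{fact:moody}
Let $k*\Pi$ be a crossed product of a field $k$ with a polycyclic-by-finite
group $\Pi$. Then $G_0(k*\Pi)$ is generated by the classes of modules induced
from the subrings $k*B$, where $B$ runs over the finite subgroups of $\Pi$.
\end{fact}

Fix an odd prime $p$ and a finite field $k$ such that $p$ divides $|k^\times|$.
Let $\mu=\gen\zeta$ be the Sylow $p$-subgroup of $k^\times$, of order $p^e$. No
generator of $\mu$ is a $p$-th power in $k$.

\begin{lem}\label{lem:domain}
Let $\Delta$ be a finitely generated, virtually abelian group containing $\mu$
as a central subgroup. Suppose that every finite subgroup of $\Delta$ is a
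cyclic $p$-group. Then $\Delta$ embeds in the multiplicative group of a
division algebra over $k$, by a map which is the identity on $\mu$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the quotient of the group algebra $k\Delta$ in which the
subgroup $\mu\le\Delta$ is identified with the scalars $\mu\le k^\times$. It is
a crossed product $k*(\Delta/\mu)$, so it is Noetherian, and $\Delta$ embeds in
$\Lambda^\times$.

Let $B/\mu$ be a finite subgroup of $\Delta/\mu$, of order $q$. As $B$ is a
cyclic $p$-group, $k*(B/\mu)\cong k[x]/(x^q-\zeta')$ for a generator $\zeta'$
of $\mu$. This is a field, because $p$ is odd and $\zeta'$ is not a $p$-th
power \cite[VI, Theorem 9.1]{Lang}. Modules over it are free. So by Fact
\ref{fact:moody}, $G_0(\Lambda)$ is generated by the class of $\Lambda$.

Let $T\le\Delta$ be a free abelian subgroup of finite index. Then $\Lambda$ is
a free module of some finite rank $m$ over the commutative domain $kT$. Rank
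over $kT$ is additive on exact sequences, so every finitely generated
$\Lambda$-module has rank divisible by $m$. For $0\ne a\in\Lambda$, the module
$\Lambda a$ is non-zero and torsion-free over $kT$, so it has rank $m$. The
left annihilator of $a$ therefore has rank $0$, and is zero. Thus $\Lambda$ is
a Noetherian domain, and it has a division ring of fractions.
\end{proof}

Let $F_0$ be the abstract free group of rank $d$, and $F$ its pro-$p$
completion.

\begin{prop}\label{prop:stage}
Let $(\w,R)$ be a good pair in $F$, and $U_0$ an open normal subgroup of $F$
containing $R$. Then there are a division algebra $D$ over $k$ and a
homomorphism $\theta\colon F_0\to D^\times$ such that
\[
F_0\cap R\ \le\ \theta^{-1}(\mu)\ \le\ U_0.
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:psi} there are a deep subgroup $N$ and an
$F$-invariant homomorphism $\psi\colon N\to\mu$ with $\psi(w_i^{q_i})=\zeta$
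for all $i$. Shrinking $N$, we may assume that $N\le U_0$. Let $M_j$ and $N_j$
be as in Proposition \ref{prop:cryst}.

We show that for some $j$ the following holds:
\begin{equation}\label{eq:generator}
\text{if $g\in F\setminus M_j$ and $g^p\in M_j$, then $\psi(g^p)$ generates
$\mu$.}
\end{equation}
Any such $g$ lies outside $N$, since $N/M_j$ is torsion-free. So if
\eqref{eq:generator} fails for all $j$, then by compactness there is
$g\in F\setminus N$ with $g^p\in R$ and $\psi(g^p)\in\mu^p$. By Proposition
\ref{prop:torsion}, $g=ur$, where $r\in R$ and $u$ is conjugate to
$w_i^{aq_i/p}$ for some $i$ and some $a$ prime to $p$. Now $g^p$ is the product
of $u^p$ and $p$ conjugates of $r$. Hence
$\psi(g^p)=\zeta^a\psi(r)^p\notin\mu^p$, a contradiction.

Fix $j$ as in \eqref{eq:generator}, and form the pro-$p$ group
\[
\widetilde\Delta=(F\times\mu)\big/\{(g,\psi(g)^{-1})\mid g\in M_j\}.
\]
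It is a central extension of $F/M_j$ by $\mu$. The image of
$\{(g,\psi(g)^{-1})\mid g\in N_j\}$ is an abelian subgroup of finite index. By
\eqref{eq:generator}, every element of order $p$ in $\widetilde\Delta$ lies in
$\mu$. So a non-trivial finite subgroup of $\widetilde\Delta$ is a $p$-group
with a unique subgroup of order $p$. As $p$ is odd, it is cyclic.

Apply Lemma \ref{lem:domain} to the abstract subgroup $\Delta$ generated by
$\mu$ and the image of $F_0$, and let $\theta$ be the composite
$F_0\to\Delta\to D^\times$. Then $\theta^{-1}(\mu)=F_0\cap M_j$, and
$R\le M_j\le U_0$.
\end{proof}

\subsection{Proof of the main result}

\begin{thm}\label{thm:main}
Let $p$ be an odd prime, $k$ a finite field such that $p$ divides $|k^\times|$,
and $P$ a finite $p$-group generated by $d$ elements. Then there are a division
algebra $D$ over $k$ and a $d$-generated $p$-group $\Gamma\le D^\times$ which
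maps onto $P$. If $P$ is not cyclic, then $\Gamma$ is infinite.
\end{thm}

Theorem \ref{thm:intro} is the case where $P$ is elementary abelian of order
$p^2$ and $k=\mathbb F_{\ell^{p-1}}$. We also get the exact range of primes.

\begin{cor}\label{cor:primes}
For primes $p$ and $\ell$ the following are equivalent.
\begin{enumerate}
\item For every division ring $D$ of characteristic $\ell$, all $p$-subgroups
of $D^\times$ are locally finite.
\item $p=2$ or $p=\ell$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{thm:intro} shows that (1) implies (2). If $p=\ell$, then $x^p=1$
implies $(x-1)^p=0$, so there are no non-trivial $p$-subgroups.

Let $\Gamma\le D^\times$ be a $2$-group. We show by induction that the elements
of order at most $2^n$ form a finite subgroup $\Gamma_n$, which is then normal.
Two involutions of $\Gamma/\Gamma_n$ generate a finite dihedral group. Its
preimage in $\Gamma$ is cyclic by Fact \ref{fact:herstein}, so the two
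involutions are equal. Hence $\Gamma_{n+1}$ is a subgroup containing $\Gamma_n$
with index at most $2$. So $\Gamma=\bigcup_n\Gamma_n$ is locally finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U_0$ be the kernel of a surjection $F\to P$, and enumerate $F_0$ as
$\gamma_1,\gamma_2,\dots$. Start from the empty family and $R_0=1$. Main Lemma
\ref{lem:main} gives good pairs $(\w_n,R_n)$ with
\[
R_1\le R_2\le\cdots\le U_0,
\]
and powers $m_n$ of $p$ with $\gamma_n^{m_n}\in R_n$. Let
$\theta_n\colon F_0\to D_n^\times$ be given by Proposition \ref{prop:stage} for
$(\w_n,R_n)$ and $U_0$. Then $\ker\theta_n\le U_0$, and
\[
\theta_n(\gamma_i)^{m_ip^e}=1\qquad\text{whenever } n\ge i.
\]

Let $D$ be the ultraproduct of the $D_n$ along a non-principal ultrafilter. It
is a division algebra over $k$. Let $\theta\colon F_0\to D^\times$ be induced
by the $\theta_n$, and put $\Gamma=\theta(F_0)$. The order of
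$\theta(\gamma_i)$ divides $m_ip^e$, so $\Gamma$ is a $p$-group. Also
$\ker\theta\le U_0$, so $\Gamma$ maps onto $F_0/(F_0\cap U_0)\cong P$. If
$\Gamma$ is finite, then it is cyclic by Fact \ref{fact:herstein}, and so is
$P$.
\end{proof}

\subsection{Concluding remarks}

\begin{rem}
The construction uses only one property of $k$: its roots of unity of $p$-power
order form a finite non-trivial group. So it goes through over
$\mathbb F_{\ell^{p-1}}(x_1,\dots,x_n)$, for example, and over the cyclotomic
field $\mathbb Q(e^{2\pi i/p})$. In the latter case one replaces Fact
\ref{fact:herstein} by the fact that finite subgroups of odd prime power order
are cyclic \cite{Amitsur}.
\end{rem}

\begin{rem}
Apart from the factor $\frac12$ in Lemma \ref{lem:mono}, Section
\ref{sec:fill} uses that $p$ is odd only in Claim \ref{cl:root}. For $p=2$ the
commensurator $H$ can be infinite dihedral. This is the same phenomenon that
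makes $2$-subgroups locally finite in Corollary \ref{cor:primes}.
\end{rem}

\begin{rem}
Although $\Gamma$ can have any prescribed finite $p$-quotient, it is not
residually finite when it is infinite. The polynomial $x^p-1$ splits over $k$,
so $D^\times$ has only one subgroup of order $p$, and every non-trivial
subgroup of $\Gamma$ contains it.
\end{rem}

We have no control over the elements of $D$ that lie outside $\Gamma$. This
suggests the following.

\begin{problem}
Is there a non-commutative division ring of positive characteristic which is
spanned additively by a periodic subgroup of its multiplicative group?
\end{problem}

\begin{thebibliography}{BLLS14}

\bibitem[Adi79]{Adian}
S.~I. Adian.
\newblock {\em The Burnside problem and identities in groups}.
\newblock Springer, 1979.

\bibitem[Ago08]{Agol}
I.~Agol.
\newblock Criteria for virtual fibering.
\newblock {\em J. Topol.}, 1:269--284, 2008.

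\bibitem[Ami55]{Amitsur}
S.~A. Amitsur.
\newblock Finite subgroups of division rings.
\newblock {\em Trans. Amer. Math. Soc.}, 80:361--386, 1955.

\bibitem[BLLS14]{BLLS}
N.~Bergeron, P.~Linnell, W.~L\"uck, and R.~Sauer.
\newblock On the growth of Betti numbers in $p$-adic analytic towers.
\newblock {\em Groups Geom. Dyn.}, 8:311--329, 2014.

\bibitem[Far98]{Farber}
M.~Farber.
\newblock Geometry of growth: approximation theorems for $L^2$ invariants.
\newblock {\em Math. Ann.}, 311:335--375, 1998.

\bibitem[Fla62]{Flanders}
H.~Flanders.
\newblock On spaces of linear transformations with bounded rank.
\newblock {\em J. London Math. Soc.}, 37:10--16, 1962.

\bibitem[Gol64]{Golod}
E.~S. Golod.
\newblock On nil-algebras and finitely approximable $p$-groups.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 28:273--276, 1964.

\bibitem[Her53]{Her53}
I.~N. Herstein.
\newblock Finite multiplicative subgroups in division rings.
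\newblock {\em Pacific J. Math.}, 3:121--126, 1953.

\bibitem[Her78]{Her78}
I.~N. Herstein.
\newblock Multiplicative commutators in division rings.
\newblock {\em Israel J. Math.}, 31:180--188, 1978.

\bibitem[HMM14]{HMM}
R.~Hazrat, M.~Mahdavi-Hezavehi, and M.~Motiee.
\newblock Multiplicative groups of division rings.
\newblock {\em Math. Proc. R. Ir. Acad.}, 114A:37--114, 2014.

\bibitem[Hue79]{Hue}
J.~Huebschmann.
\newblock Cohomology theory of aspherical groups and of small cancellation
groups.
\newblock {\em J. Pure Appl. Algebra}, 14:137--143, 1979.

\bibitem[KLM88]{KLM}
P.~H. Kropholler, P.~A. Linnell, and J.~A. Moody.
\newblock Applications of a new $K$-theoretic theorem to soluble group rings.
\newblock {\em Proc. Amer. Math. Soc.}, 104:675--684, 1988.

\bibitem[KS20]{KS}
T.~Koberda and A.~I. Suciu.
\newblock Residually finite rationally $p$ groups.
\newblock {\em Commun. Contemp. Math.}, 22, 2020.

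\bibitem[Lab67]{Labute}
J.~P. Labute.
\newblock Alg\`ebres de Lie et pro-$p$-groupes d\'efinis par une seule
relation.
\newblock {\em Invent. Math.}, 4:142--158, 1967.

\bibitem[Lan02]{Lang}
S.~Lang.
\newblock {\em Algebra}.
\newblock Springer, revised third edition, 2002.

\bibitem[LS07]{LS}
P.~Linnell and T.~Schick.
\newblock Finite group extensions and the Atiyah conjecture.
\newblock {\em J. Amer. Math. Soc.}, 20:1003--1051, 2007.

\bibitem[Moo89]{Moody}
J.~A. Moody.
\newblock Brauer induction for $G_0$ of certain infinite groups.
\newblock {\em J. Algebra}, 122:1--14, 1989.

\bibitem[Osi11]{Osin}
D.~Osin.
\newblock Rank gradient of torsion groups.
\newblock {\em Bull. Lond. Math. Soc.}, 43:10--16, 2011.

\bibitem[Sch14]{Schreve}
K.~Schreve.
\newblock The strong Atiyah conjecture for virtually cocompact special groups.
\newblock {\em Math. Ann.}, 359:629--636, 2014.

\bibitem[SP12]{SP}
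J.-C. Schlage-Puchta.
\newblock A $p$-group with positive rank gradient.
\newblock {\em J. Group Theory}, 15:261--270, 2012.

\bibitem[SW86]{SW}
M.~Shirvani and B.~A.~F. Wehrfritz.
\newblock {\em Skew linear groups}, volume 118 of {\em London Math. Soc.
Lecture Note Series}.
\newblock Cambridge University Press, 1986.

\bibitem[Wis21]{Wise}
D.~T. Wise.
\newblock {\em The structure of groups with a quasiconvex hierarchy}, volume
209 of {\em Annals of Mathematics Studies}.
\newblock Princeton University Press, 2021.

\end{thebibliography}

\end{document}
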